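\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\cA{\mathcal{A}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Regularity of tilings by polycubes]{Regularity and irrationality of tilings by congruent polycubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{52C22, 05B45, 52C23}

\begin{abstract}
The regularity problem for polycubes asks whether a polycube that tiles $\R^d$ by congruent copies can always do so with all of its copies aligned with one cubic grid. The answer is known to be positive in the plane, and in every dimension if only translations are allowed. We prove that in general it is positive exactly when $d\leq 4$. For every $d\geq 5$ we construct a single connected polycube that tiles $\R^d$, but only with the help of irrational rotations. The obstruction to a tiling on the grid is a configuration of Kochen--Specker type. The positive result rests on an extension of Keller's theorem to tilings by cubes that need not be parallel.
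\end{abstract}

\maketitle

\section{Introduction}

A \emph{cell} of $\R^d$ is a cube $z+[0,1]^d$ with $z\in\Z^d$. Two cells are \emph{neighbors} if they share a facet, and a \emph{polycube} is a finite union of cells that is connected under this relation. A \emph{tiling} by a polycube $P$ is a covering of $\R^d$ by isometric copies of $P$, called \emph{tiles}, with disjoint interiors. Tilings by a finite family of polycubes are defined in the same way. A tiling is \emph{regular} if, after one isometry of $\R^d$, every tile is a union of cells.

A polycube thus poses two tiling problems, a geometric one in $\R^d$ and a combinatorial one in $\Z^d$. The \emph{regularity problem}, raised in \cite{MO}, asks whether they are equivalent: must a polycube that tiles $\R^d$ have a regular tiling?

For tilings by translates the answer is positive, since one can round the translation vectors down. It is also positive in the plane, where a tiling by unit squares consists of parallel strips that can be shifted onto the grid (see, e.g., \cite[Section 1]{DL2}). For $d\geq3$, however, the unit cubes of a tiling can have infinitely many orientations, and we are not aware of an earlier answer in any of these dimensions. The recent proof that tiling by one polycube is undecidable \cite{DL1}, which builds on \cite{GT,OAI}, avoids the issue by equipping the tile with keys that force a common grid. In this paper we solve the regularity problem in all dimensions.

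\subsection{Regular and irrational tilings}
Our main result is the following.

\begin{theorem}[Solution of the regularity problem]\label{thm:main}
Every polycube that tiles $\R^d$ has a regular tiling if and only if $d\leq4$.
\end{theorem}

We prove a stronger form of each half. Call a tiling \emph{proper} if its tiles are placed by orientation-preserving isometries.

\begin{theorem}[Regularity up to dimension four]\label{thm:low}
Let $d\leq4$. A finite family of polycubes that tiles $\R^d$ has a regular tiling. If it has a proper tiling, then it has a proper regular tiling.
\end{theorem}

\begin{theorem}[An irrational polycube]\label{thm:high}
For every $d\geq5$ there is a polycube $P\subset\R^d$ such that:
\begin{itemize}
\item[(i)] $P$ has a proper tiling of $\R^d$;
\item[(ii)] every tiling by $P$, proper or not, contains tiles $gP$ and $g'P$ such that the linear part of $g^{-1}g'$ has an irrational entry.
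\end{itemize}
\end{theorem}

In a regular tiling these linear parts are signed permutation matrices, so Theorem~\ref{thm:main} follows. Part (ii) also shows that passing to a finer grid does not help. Its proof has a further consequence.

\begin{corollary}\label{cor:aperiodic}
No tiling by the polycube constructed for Theorem~\ref{thm:high} is invariant under a full rank lattice of translations.
\end{corollary}

This aperiodicity comes from layers that are rotated incommensurably, as it does for the Schmitt--Conway--Danzer biprism \cite{Dan}.

Subdividing the tiles turns a tiling by polycubes into a tiling by unit cubes. An \emph{axis} of a cube is a line through the origin parallel to one of its edges. The following structural result is due to Keller \cite{Kel} when all the cubes are parallel.

\begin{theorem}[Keller's theorem for rotated cubes]\label{thm:keller}
In any tiling of $\R^d$ by unit cubes, any two distinct cubes have a common axis along which their centers differ by a non-zero integer.
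\end{theorem}

\subsection{Outline of the proofs}
\begin{itemize}
\item[(1)] In Section~\ref{sec:low} we obtain Theorem~\ref{thm:keller} by sliding classes of cubes along a shared axis. For $d\leq4$ it leaves so few possibilities for the orientations that the tiles can be turned onto the grid without collisions. This proves Theorem~\ref{thm:low}.
\item[(2)] In Section~\ref{sec:plane} we set up a matching problem on the triangular lattice, in which each triangle carries an orthogonal frame of $\R^3$ and neighboring frames share prescribed lines. It has a solution, but no rational one.
\item[(3)] In Section~\ref{sec:lattices} we encode the finitely many roles that a triangle can play as the solutions of a system of translational tiling equations in $\Z^{d-2}$. This allows one tile to play all of them.
\item[(4)] In Section~\ref{sec:tile} we build $P\subset\R^2\times\R^{d-2}$. Its copies are forced to assemble into infinite layers, one for each triangle. Adjacent layers interlock exactly as the matching problem demands, and Theorem~\ref{thm:high} follows.
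\end{itemize}

\subsection{Notation}
For subsets $A,T$ of an Abelian group, the sum $A+T$ is \emph{direct}, and is written $A\oplus T$, if the sums $a+t$ are all distinct. Two sets in $\R^d$ \emph{overlap} if their intersection has positive measure. A \emph{frame} of $\R^d$ is a set of $d$ mutually orthogonal lines through the origin. The frame of a cube, or of a tile, is the set of its axes. Two linear maps \emph{agree} on a line if they agree at each of its points.

\section{From a tiling to a regular tiling}\label{sec:low}

In this section we prove Theorems~\ref{thm:keller} and~\ref{thm:low}.

\subsection{Sliding along an axis}
We follow the classical proof of Keller's theorem \cite{Kel,Per}. The same technique, moving the parts of a tiling that are invariant in some direction, is used in \cite[Section 2]{DGGM} to bring translational tilings by polygonal sets onto the grid.

Fix a tiling by unit cubes and a unit vector $n$. Among the cubes with axis $\R n$, those whose centers $c$ have a given value of $c\cdot n$ modulo $1$ form an \emph{$n$-class}.

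\begin{lemma}[Classes slide]\label{lem:slide}
For almost every line parallel to $n$, if the line meets a cube of some $n$-class, then all the cubes it meets are in that class. Consequently:
\begin{itemize}
\item[(i)] translating one $n$-class by any multiple of $n$ gives another tiling;
\item[(ii)] if $n$ is a coordinate vector, $z$ is a cell, and $z+n$ or $z-n$ is a cube of the tiling, then every cube overlapping $z$ has axis $\R n$ and has the same projection to $\R n$ as $z$.
\end{itemize}
\end{lemma}

\begin{proof}
The tiling is locally finite, so almost every line parallel to $n$ avoids all faces of dimension at most $d-2$. Suppose that such a line meets a cube $Q$ with axis $\R n$. It leaves $Q$ at a point $x$ in the relative interior of a facet normal to $n$. Some other cube $Q'$ contains $x$, necessarily in the relative interior of a facet. Near $x$ the two cubes are half-spaces with disjoint interiors. Hence this facet of $Q'$ is also normal to $n$, and $Q'$ is in the class of $Q$. Continuing in both directions, we cover a neighborhood of the line by cubes of this class.

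Part (i) follows because the class covers all or none of almost every line. For (ii), note that a set of lines of positive measure meets both the given cube and $z\pm n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:keller}]
Suppose that the statement fails for cubes $Q\neq Q'$ with centers $c,c'$. Let $n_1,\dots,n_d$ be unit vectors along the axes of $Q$. If $(c-c')\cdot n_i\neq0$, then $Q'$ is not in the $n_i$-class of $Q$, and we slide this class until $(c-c')\cdot n_i=0$. This changes neither the frames nor the other coordinates of $c-c'$. Doing so for $i=1,\dots,d$ gives a tiling in which two cubes have the same center, a contradiction.
\end{proof}

\subsection{Reduction to a choice of rotations}

\begin{definition}[Straightening]
A \emph{straightening} of tiles $P_1,\dots,P_m$ is a choice of $\rho_1,\dots,\rho_m\in SO(d)$ such that $\rho_i$ takes the frame of $P_i$ to the standard frame and no two of the sets $\rho_iP_i$ overlap.
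\end{definition}

To check the last condition, it is enough to find, for any two cubes of $P_i$ and $P_j$, a common axis on which $\rho_i$ and $\rho_j$ agree and along which the centers differ by at least $1$. By Theorem~\ref{thm:keller}, this is possible whenever $\rho_i$ and $\rho_j$ agree on all the common axes of $P_i$ and $P_j$.

\begin{lemma}[Straightening suffices]\label{lem:straight}
Suppose that every finite set of tiles in a tiling by a finite family of polycubes has a straightening. Then the family has a regular tiling, which is proper if the given tiling is.
\end{lemma}

\begin{proof}
Straighten the tiles meeting the ball of radius $R$ about the origin. Each becomes a translate of a union of cells, and we round its translation vector down in every coordinate. This moves a cube $y+[0,1]^d$ to $\lfloor y\rfloor+[0,1]^d$, so it creates no overlaps. The resulting tiles lie in the ball of radius $R+O(1)$ and cover all but $O(R^{d-1})$ of its volume. As $R\to\infty$, they therefore cover arbitrarily large boxes. Translating these boxes to the origin and passing to a limit gives a regular tiling. All the motions applied to the tiles preserve orientation.
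\end{proof}

\subsection{Intersecting families of frames}

\begin{lemma}\label{lem:frames}
Consider a non-empty family of frames of $\R^d$, any two of which share a line.
\begin{itemize}
\item[(i)] If $d=3$, then some line belongs to all the frames, and no other line belongs to two distinct frames.
\item[(ii)] If $d=4$, then either some line belongs to all the frames, or there are three mutually orthogonal lines of which every frame contains at least two.
\end{itemize}
\end{lemma}

\begin{proof}
Distinct frames share at most $d-2$ lines. If three frames $F_1,F_2,F_3$ have no common line, choose $a_i\in F_j\cap F_k$ for $\{i,j,k\}=\{1,2,3\}$. Then $a_i\notin F_i$, and $a_1,a_2,a_3$ are distinct and mutually orthogonal. For $d=3$ this is impossible, since a frame containing $a_2$ and $a_3$ contains $a_1$. So the unique line shared by two distinct frames lies in every frame, which proves (i).

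Let $d=4$, and suppose that no line belongs to all the frames. We claim that some three frames have no common line. Otherwise, any two distinct frames share exactly two lines, since a single shared line would lie in every frame. Let $F\cap F'=\{a,b\}$ and take a frame $F''$ not containing $a$. Then $F''\cap F=\{b,c\}$ and $F''\cap F'=\{b,c'\}$ with $c\neq c'$. The lines $a,b,c,c'$ are mutually orthogonal, so they make up both $F$ and $F'$. This contradiction proves the claim.

Take $F_i$ and $a_i$ as above, and let $a_4$ complete $a_1,a_2,a_3$ to a frame. For $i\leq3$, call a line \emph{$i$-oblique} if it lies in the plane $a_i+a_4$ and differs from $a_i$ and $a_4$. Then $F_i$ consists of $a_j$, $a_k$ and two $i$-oblique lines. An $i$-oblique line cannot lie in one frame with $a_i$, or with a $j$-oblique line for $j\neq i$. Suppose that a frame of the family contains neither $a_1$ nor $a_2$. It meets $F_3$ in a $3$-oblique line, so it does not contain $a_3$. It then meets $F_1$ in a $1$-oblique line, which is impossible. By symmetry, (ii) follows.
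\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
By Lemma~\ref{lem:straight}, we need only straighten finitely many tiles $P_1,\dots,P_m$. By Theorem~\ref{thm:keller}, any two frames in the tiling share a line. For $d\leq2$ they are all equal and there is nothing to prove. For $d=3$ they have a common line $\R n$, with $|n|=1$. For each frame choose one rotation that takes it to the standard frame and takes $n$ to $e_3$. By Lemma~\ref{lem:frames}(i), these rotations agree on common axes.

Let $d=4$. In the second case of Lemma~\ref{lem:frames}(ii), we may assume that the three lines are $\R e_1,\R e_2,\R e_3$. Each non-standard frame is taken to the standard one by a rotation of a plane $\R e_i+\R e_4$ that fixes its orthogonal complement. Choose one such rotation for each of these frames, and use the identity for the standard frame. A line common to two distinct frames is one of $\R e_1,\R e_2,\R e_3$, and both rotations fix it. We thus have a straightening.

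In the remaining case we may assume that every frame contains $\R e_4$. Call $x_4$ the height, and let $F_i$ be the frame of $\R^3$ formed by the other axes of $P_i$. Since $P_i$ has connected interior, the heights of its interior points form an open interval $I_i$. Order the tiles by the left endpoints of these intervals. We choose inductively $\rho_i\in SO(3)$, taking $F_i$ to the standard frame, so that
\begin{equation}\label{eq:agree}
\rho_i\text{ and }\rho_j\text{ agree on every line of }F_i\cap F_j\text{ whenever }I_i\cap I_j\neq\emptyset.
\end{equation}
At step $i$, consider those $j<i$ for which $I_j$ meets $I_i$. These intervals all contain the points just above the left endpoint of $I_i$. A generic horizontal section at such a height is a tiling of $\R^3$ by unit cubes in which $F_i$ and all these $F_j$ occur. If $F_i$ equals one of the $F_j$, set $\rho_i=\rho_j$. Otherwise, by Theorem~\ref{thm:keller} and Lemma~\ref{lem:frames}(i), all the intersections $F_i\cap F_j$ consist of the same single line. The $\rho_j$ agree on it by induction, and we choose $\rho_i$ to agree with them.

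Extend each $\rho_i$ by fixing $e_4$. Two cubes whose centers differ in height by at least $1$ remain separated along $e_4$. Any other two cubes meet a common generic horizontal section, and they remain separated by \eqref{eq:agree} and Theorem~\ref{thm:keller} applied to that section.
\end{proof}

\section{Encoding a graph as a matching problem}\label{sec:plane}

In this section we construct the obstruction behind Theorem~\ref{thm:high}.

\subsection{A planar Kochen--Specker configuration}
The gadget in the next proof is due to Kochen and Specker \cite{KS}, and its vectors are taken from the thirteen rays of Yu and Oh \cite{YO} (see also \cite{MR}). We need a planar version with short faces.

\begin{lemma}\label{lem:graph}
There is a connected plane graph $G$ that is not $3$-colorable, in which all degrees are at most $6$ and every face is bounded by a cycle of length at most $6$, together with lines $\ell(v)\subset\R^3$ such that $\ell(v)\perp\ell(w)$ for every edge $vw$.
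\end{lemma}

\begin{proof}
Take two terminals $h,h'$, two triangles $xx'x''$ and $yy'y''$, and the edges $hx$, $hy$, $h'x'$, $h'y'$, $x''y''$. Draw this gadget inside the hexagon $hxx'h'y'y$, so that its inner faces are two triangles and two pentagons. If $h$ and $h'$ had the same color in a $3$-coloring, then $x''$ and $y''$ would both have that color. So the terminals receive different colors. The vectors
\begin{align*}
h&=(1,1,1),& x&=(1,-1,0),& x'&=(1,1,0),& x''&=(0,0,1),\\
h'&=(-1,1,1),& y&=(1,0,-1),& y'&=(1,0,1),& y''&=(0,1,0)
\end{align*}
are orthogonal along the edges. By symmetry, the terminals may be assigned any two of the four long diagonals of $[-1,1]^3$.

Assign these four diagonals to the vertices of a plane $K_4$, and replace each edge by a gadget. The result is not $3$-colorable. Each face of $K_4$ has become a $9$-cycle $v_0\cdots v_8$ with terminals $v_0,v_3,v_6$. Inside it add a vertex $u$ joined to $v_1$ and $v_5$, and a vertex $u'$ joined to $u$ and $v_7$. This splits it into faces of lengths $6,5,6$. We can choose $\ell(u)$ and $\ell(u')$ because any two lines in $\R^3$ have a common perpendicular. The terminals have degree $6$, and all other degrees are at most $4$.
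\end{proof}

\subsection{The matching problem}
Consider the tiling of the plane by equilateral triangles, and number its three edge directions $p=1,2,3$. The half-turns about the midpoints of the edges of one triangle generate a group $\Gamma$. It preserves each direction and acts simply transitively on the triangles.

We use vectors of $\Z^3$ as labels for the edges. The \emph{axis labels} are $e_1,e_2,e_3$. The \emph{bonds} are the vectors $(\pm1,2,k)$ with $k\geq4$, and the \emph{mate} of the bond $(\varepsilon,2,k)$ is $(-\varepsilon,2,k)$. The coordinates of the bonds play no part until Section~\ref{sec:lattices}.

\begin{definition}[Roles, solutions]\label{def:solution}
A \emph{role} is a triple $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of labels. A \emph{solution} for a set $J$ of roles assigns to each triangle a role in $J$ and an ordered frame $(\ell_1,\ell_2,\ell_3)$ of $\R^3$, subject to the following rule. If triangles with data $\lambda,(\ell_i)$ and $\lambda',(\ell_i')$ share an edge of direction $p$, then either
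\begin{itemize}
\item[(a)] $\lambda_p=e_i$ and $\lambda_p'=e_{i'}$ are axis labels, and $\ell_i=\ell'_{i'}$; or
\item[(b)] $\lambda_p$ is a bond, $\lambda'_p$ is its mate, and the ordered frames are equal.
\end{itemize}
A solution is \emph{rational} if each of its lines is spanned by a unit vector in $\Q^3$.
\end{definition}

\begin{proposition}\label{prop:matching}
There is a finite set $J$ of at least two roles that has a solution but no rational solution.
\end{proposition}

The proof uses interlocking keys, a standard device going back to Golomb \cite{Gol}. We record the form in which we need it, here and in Section~\ref{sec:tile}. Let $R$ be a set of vertices of a graph. A path $z_0,\dots,z_m$ in $R$ is a \emph{tail} of $R$, with \emph{tip} $z_0$, if $z_0$ has one neighbor in $R$ and each of $z_1,\dots,z_{m-1}$ has two.

\begin{lemma}[Filling a socket]\label{lem:socket}
Let $z_0,\dots,z_m$ be a path, and let $R$ be a connected set of more than $m$ vertices containing $z_0$. Suppose that, for $i<m$, no neighbor of $z_i$ other than $z_{i\pm1}$ lies in $R$. Then the path is a tail of $R$.
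\end{lemma}

\begin{proof}
If $z_{i+1}$ were the first vertex of the path outside $R$, then $\{z_0,\dots,z_i\}$ would be a component of $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:matching}]
\emph{The regions.} Place a point in each face of the graph $G$ of Lemma~\ref{lem:graph}, join it to the vertices of that face, and erase the edges of $G$. The new plane graph has degrees at most $6$, and it has one quadrilateral face $R_e$ for each edge $e$ of $G$. We call its edges \emph{sides}. Each side ends at a vertex $v$ of $G$ and separates $R_e$ from $R_{e'}$, where $e,e'$ are consecutive edges at $v$.

As the degrees are at most $6$, we can redraw this graph so that the sides leave each vertex along distinct rays of a fine triangular lattice. We then replace the rest of each side by a nearby simple lattice path, and cut off the unbounded face by a large lattice parallelogram $\Pi$. Finally, we dilate the picture by a large integer, keeping the lattice fixed. Now $\Pi$ is partitioned into edge-connected sets of triangles $R_e$, called \emph{regions}. They are as thick as we wish, and every side contains a long straight segment.

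For each side, and each ordering $R,R'$ of the two regions that it separates, we make the following change. Pick a lattice edge well inside the straight segment. Let $p$ be its direction and let $p',p''$ be the other directions. Start at the triangle of $R$ on this edge, and cross edges in the directions given by the word
\[
(p\,p')^{10}(p''p')^k .
\]
This walk enters $R'$ along a straight strip, and then makes an obtuse turn into a strip parallel to the segment. Transfer the triangles it visits from $R'$ to $R$, and call them a \emph{hook}. We use a different $k\geq1$ for each hook, and we take the dilation so large that the hooks are far from each other and from the rest of the boundaries.

The regions remain connected. Read from its tip, a hook is a tail that first uses its third direction at step $2k+2$. Any other triangle with only one neighbor in its region lies in a $60^\circ$ corner, and that neighbor has three neighbors in the region. Hence every tail that uses all three directions starts at the tip of a hook, and its sequence of directions identifies the hook.

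\emph{The roles.} For each edge $e=vw$ of $G$, choose an ordered frame $F_e$ containing $\ell(v)$ and $\ell(w)$, in positions $i(e,v)$ and $i(e,w)$. We label the lattice edges of $\Pi$ on both sides. An edge interior to a region gets a bond on one side and its mate on the other, and no bond is used twice. An edge between $R_e$ and $R_{e'}$ belongs to a (modified) side ending at some vertex $v$ of $G$. It gets the label $e_{i(e,v)}$ in $R_e$ and the label $e_{i(e',v)}$ in $R_{e'}$. An edge on $\partial\Pi$ gets the label $e_1$. Each triangle of $\Pi$ now has its own role, and we let $J$ be the set of these roles. Placing $F_e$ on $R_e$ and repeating $\Pi$ periodically gives a solution.

\emph{No solution is rational.} Consider any solution. By rule (b), its bonds partition the triangles into copies $\gamma R_e$ of regions, with $\gamma\in\Gamma$. Each copy carries the roles of $R_e$ and a constant ordered frame. Suppose that $\gamma R'$ is such a copy, and that $R$ shares a side with $R'$. Let $z_0$ be the tip of the hook of $R$ on this side. By Lemma~\ref{lem:socket}, the copy containing $\gamma z_0$ has the image of this hook as a tail. It is therefore a copy of $R$ with the tip at $\gamma z_0$, so it is $\gamma R$. It follows that, for some $\gamma$, all the copies $\gamma R_e$ occur.

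Fix a vertex $v$ of $G$. Going around $v$ and using rule (a), we see that the line in position $i(e,v)$ of the frame on $\gamma R_e$ is the same for all edges $e$ at $v$. Call it $\ell^*(v)$. Adjacent vertices receive orthogonal lines.

Suppose that the solution is rational. We use the coloring of Godsil and Zaks \cite{GZ}. Each $\ell^*(v)$ is spanned by a primitive integer vector of integer length. Reduction modulo $4$ shows that exactly one of its coordinates is odd. Color $v$ by the position of that coordinate. Vectors of the same color have odd inner product, so we have a $3$-coloring of $G$, a contradiction.
\end{proof}

\section{Encoding the roles as lattices}\label{sec:lattices}

From now on, fix $J$ as in Proposition~\ref{prop:matching}, and let $D=d-2\geq3$. We identify $\R^3$ with the span of the first three coordinates of $\R^D$, and set
\[
a\coloneqq e_1+e_2+e_3,\qquad \bar a\coloneqq-e_1+e_2+e_3.
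\]
In this section we find tiling equations in $\Z^D$ whose solutions are cosets of lattices, and show how to read a role from such a lattice. The method of expressing constraints by systems of tiling equations is due to Greenfeld and Tao \cite{GT}. Encodings that test a set of translations in several coprime moduli appear in \cite{OAI,DL1,DL2}. The argument below is self-contained.

\subsection{Settings and transversals}
Choose $\kappa\geq4$ so that all the labels in $J$ belong to
\[
\cN\coloneqq\{e_1,e_2,e_3\}\cup\{(\pm1,2,k)\colon 4\leq k\leq\kappa\}.
\]
Let $\cQ$ consist of the prime $3$ and of distinct primes
\[
r_1,r_2,r_3,\qquad s_k\quad(4\leq k\leq D),\qquad q_\lambda\quad(\lambda\in J),
\]
each larger than $10\kappa^2$. Let $N$ be the product of the primes in $\cQ$. By considering $2\times2$ minors, we see that two labels, or signed permutations of labels, are proportional modulo one of the large primes only if they are equal up to sign.

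Put $\cN_3=\{a\}$, $\cN_{s_k}=\{e_k\}$, and $\cN_q=\cN$ for the other $q\in\cQ$. In all cases $q>|\cN_q|^2$. A \emph{setting} is a choice $\nu=(\nu_q)_{q\in\cQ}$ of vectors $\nu_q\in\cN_q$. It determines a lattice of index $N$,
\[
\Lambda_\nu\coloneqq\{x\in\Z^D\colon \nu_q\cdot x\equiv0\pmod q\text{ for all }q\in\cQ\}.
\]
A \emph{clause} is a list of vectors $v_q\in\F_q^D$, indexed by at least two of the primes in $\cQ$. A setting \emph{satisfies} the clause if $\nu_q\cdot v_q=0$ for one of these primes. We call a setting \emph{admissible} if it satisfies the following clauses:
\begin{itemize}
\item[(C1)] the clause with $v_{q_\lambda}=e_1$ for all $\lambda\in J$;
\item[(C2)] for each $\lambda\in J$, each $p$, and each $v\in\F_{r_p}^D$ with $\lambda_p\cdot v=0$, the clause with $v_{q_\lambda}=e_2+e_3$ and $v_{r_p}=v$.
\end{itemize}
Then
\begin{equation}\label{eq:roles}
\{(\nu_{r_1},\nu_{r_2},\nu_{r_3})\colon\nu\text{ admissible}\}=J.
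\end{equation}
Indeed, (C1) gives a role $\lambda$ with $\nu_{q_\lambda}\in\{e_2,e_3\}$, and (C2) then forces $\nu_{r_p}=\lambda_p$ for each $p$. Conversely, given $\lambda\in J$, take $\nu_{r_p}=\lambda_p$, $\nu_{q_\lambda}=e_2$, and $\nu_{q_{\lambda'}}=e_1$ for $\lambda'\neq\lambda$. We call $(\nu_{r_1},\nu_{r_2},\nu_{r_3})$ the \emph{role of $\nu$}.

\begin{definition}[Transversal]
A finite set $A\subset\Z^D$ is a \emph{transversal} if $A\oplus\Lambda_\nu=\Z^D$ for every admissible $\nu$.
\end{definition}

Let $n=r_1r_2r_3\prod_\lambda q_\lambda$, and define the staircase
\[
\Sigma\coloneqq\{0,e_1,e_1+e_2\}+\{0,a,\dots,(n-1)a\}+\sum_{k=4}^D\{0,e_k,\dots,(s_k-1)e_k\}.
\]
This set of $N$ points is a transversal. Indeed, the class of a point modulo $\Lambda_\nu$ determines its first summand through the prime $3$ and its last summands through the primes $s_k$. It then determines the second summand, since $\nu_q\cdot a\not\equiv0\pmod q$ for $q\mid n$. Note that $\Sigma$ is connected and that $\Sigma-\Sigma$ contains every $\pm e_k$.

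\begin{lemma}[Forcing a lattice]\label{lem:force}
There is a finite family $\cA$ of transversals with the following property. If $0\in T\subset\Z^D$, $\Sigma\oplus T=\Z^D$, and $A+T$ is direct for every $A\in\cA$, then $T=\Lambda_\nu$ for an admissible $\nu$.
\end{lemma}

\begin{proof}
Let $H=\Z^D/N\Z^D=\bigoplus_{q\in\cQ}\F_q^D$. We put in $\cA$ the transversals $(\Sigma\setminus\{0\})\cup\{w\}$ for $w=\pm Ne_k$, and one transversal for each subset of $H$ that is the image of a transversal.

Let $t\in T$ and $w=\pm Ne_k$, and write $w+t=x+t'$ with $x\in\Sigma$ and $t'\in T$. Directness for $(\Sigma\setminus\{0\})\cup\{w\}$ forces $x=0$. Thus $T$ is $N\Z^D$-periodic, and we regard it as a subset of $H$ of size $N^{D-1}$. By counting, $A\oplus T=H$ for the image $A$ of every transversal.

We next show that $T=\Lambda_\nu$ for some setting $\nu$. Let
\[
U_q\coloneqq\{u\in\F_q^D\colon\mu\cdot u\neq0\text{ for all }\mu\in\cN_q\}.
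\]
Let $\ell_q\subset\F_q^D$ be the line spanned by $e_1$ if $q=3$, by $e_k$ if $q=s_k$, and by $\bar a$ otherwise. These vectors lie in $U_q$. If $w\in H$ has a component $w_q\in U_q$, then
\[
\{0,w,\dots,(q-1)w\}+\sum_{q'\neq q}\ell_{q'}
\]
is the image of a transversal and contains $0$ and $w$. Hence $w\notin T-T$. So the projection $T_q$ of $T$ to $\F_q^D$ has no difference in $U_q$. In particular, it meets each coset of $\ell_q$ at most once, and $|T_q|\leq q^{D-1}$. Since $|T|=N^{D-1}$, we get $T=\prod_qT_q$ and $|T_q|=q^{D-1}$.

Let $M=|\cN_q|$. For each $t\in T_q$, the set $T_q$ is covered by the $M$ hyperplanes $t+\mu^\perp$, $\mu\in\cN_q$. Taking $t=0$, we find $\nu_q\in\cN_q$ with $|T_q\cap\nu_q^\perp|\geq q^{D-1}/M$. If some $t\in T_q$ were outside $\nu_q^\perp$, the hyperplanes through $t$ would give $|T_q\cap\nu_q^\perp|\leq Mq^{D-2}$, contradicting $q>M^2$. Thus $T_q=\nu_q^\perp$ for every $q$, and $T=\Lambda_\nu$.

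It remains to show that $\nu$ is admissible. We alter the factors of $\bigoplus_q\ell_q$ in one element each, a familiar device in the factorization theory of Abelian groups \cite{SS}. Take a clause, and list its primes in a cyclic order $q(1),\dots,q(m)$. Define subsets of $H$ by
\[
E_{q(i)}\coloneqq(\ell_{q(i)}\setminus\{0\})\cup\{v_{q(i-1)}\},
\]
and by $E_q\coloneqq\ell_q$ for the primes not in the clause. We claim that, for any setting $\nu'$, the $N$ sums $\sum_qx_q$ with $x_q\in E_q$ represent each class modulo $\Lambda_{\nu'}$ once if and only if $\nu'$ satisfies the clause.

The characters of $H$ that are trivial on $\Lambda_{\nu'}$ are
\[
\chi(y)=\prod_q\exp\bigl(2\pi\sqrt{-1}\,c_q\,(\nu'_q\cdot y_q)/q\bigr),\qquad c_q\in\F_q.
\]
The sums fail to represent each class once exactly when there is a non-trivial $\chi$ with $\sum_{E_q}\chi\neq0$ for all $q$. Such a $\chi$ has $c_q=0$ outside the clause, so $c_{q(i)}\neq0$ for some $i$. Whenever $c_{q(i)}\neq0$, we have
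\[
\sum_{E_{q(i)}}\chi=\chi(v_{q(i-1)})-1.
\]
This is non-zero only if $c_{q(i-1)}\neq0$ and $\nu'_{q(i-1)}\cdot v_{q(i-1)}\neq0$. Going around the cycle, we find that $\nu'$ violates the clause. Conversely, if it does, then taking $c_q=1$ on the clause and $c_q=0$ elsewhere gives such a $\chi$. This proves the claim.

For each clause in (C1) and (C2), the claim shows that $\sum_qE_q$ is the image of a transversal. It therefore tiles $H$ with $T=\Lambda_\nu$, and by the claim again, $\nu$ satisfies the clause.
\end{proof}

\subsection{Displaying a label}
For $p\in\{1,2,3\}$ and $\mu\in\cN$, let
\begin{gather*}
B_{p,\mu}\coloneqq\{x\in\Z^D\colon r_p\mid\mu\cdot x,\text{ and }s_k\mid x_k\text{ for all }k\geq4\},\\
X^+_{p,\mu}\coloneqq B_{p,\mu}+\{a,-a\},\qquad X^-_{p,\mu}\coloneqq B_{p,\mu}+\{\bar a,-\bar a\}.
\end{gather*}
There are sets $A_p^+$ and $A_p^-$, each contained in a transversal, such that
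\begin{equation}\label{eq:ports}
A_p^+\oplus\Lambda_\nu=X^+_{p,\lambda_p},\qquad A_p^-\oplus\Lambda_\nu=\Z^D\setminus X^-_{p,\lambda_p}
\end{equation}
for every admissible $\nu$, where $\lambda$ is the role of $\nu$. To see this, keep the notation of the last proof. Let $H_p$ be the sum of the lines $\ell_q$ with $q\notin\{r_p,s_4,\dots,s_D\}$, and let $a_p,\bar a_p\in\F_{r_p}^D$ be the reductions of $a,\bar a$. Then $H_p\oplus\Lambda_\nu=B_{p,\lambda_p}$ in $H$. We take for $A_p^+$ and $A_p^-$ sets of representatives in $\Z^D$ of
\[
H_p+\{\pm a_p\}\qquad\text{and}\qquad\Bigl(\sum_q\ell_q\Bigr)\setminus\bigl(H_p+\{\pm\bar a_p\}\bigr).
\]
These two sets lie in $\F_{r_p}a_p+\sum_{q\neq r_p}\ell_q$ and $\sum_q\ell_q$ respectively, which are images of transversals.

Put $L=100d^2$. For $X\subset\Z^D$ let $[X]\coloneqq L(X+[-\frac12,\frac12]^D)$, which is a union of cells, and write $Y^\pm_{p,\mu}\coloneqq[X^\pm_{p,\mu}]$. These patterns have density less than $\frac12$. The next lemma shows that they enforce the rule of Definition~\ref{def:solution}.

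\begin{lemma}[Matching patterns]\label{lem:match}
Let $\varphi$ be an isometry of $\R^D$ with linear part $h$, and suppose that $\varphi(Y^+_{p',\mu'})\subset Y^-_{p,\mu}$. Then $p'=p$, $he_k=\pm e_k$ for $k\geq4$, and either
\begin{itemize}
\item[(a)] $\mu=e_i$ and $\mu'=e_{i'}$ are axis labels, and $he_{i'}=\pm e_i$; or
\item[(b)] $\mu$ is a bond, $\mu'$ is its mate, and $he_i=\pm e_i$ for $i=1,2,3$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $I$ consist of the indices $k\geq4$ and the indices of the non-zero coordinates of $\mu$. Membership in $X^-_{p,\mu}$ depends only on the coordinates in $I$. Suppose that $x\in\{-1,0,1\}^I$ is the difference of two points in the projection of $X^-_{p,\mu}$ to $\Z^I$. Since the primes are large, $x_k=0$ for $k\geq4$ and $\mu\cdot x\in\{0,\pm2\mu\cdot\bar a\}$. For an axis label this gives $x=0$. For $\mu=(\varepsilon,2,m)$ we have $|\mu\cdot x|\leq m+3<2\mu\cdot\bar a$. So $\mu\cdot x=0$, and again $x=0$ because $m\geq4$. Thus every connected component of $Y^-_{p,\mu}$ is the product of a cube of side $L$ in $\R^I$ with the span of the other coordinates.

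For $x'\in X^+_{p',\mu'}$, the cube $\varphi([\{x'\}])$ lies in one component. Its width in the direction $e_k$ is $L\|h^{-1}e_k\|_1$, and for $k\in I$ this is at most $L$. Hence there is a signed permutation matrix $\sigma$ with $\sigma^{-1}e_k=h^{-1}e_k$ for all $k\in I$. Moreover, the cube and the component have the same projection to $\R^I$. Comparing centers, we find $w\in\Z^D$ with
\begin{equation}\label{eq:incl}
\sigma X^+_{p',\mu'}+w\subset X^-_{p,\mu}.
\end{equation}

Write $B=B_{p,\mu}$ and $B'=B_{p',\mu'}$. By \eqref{eq:incl}, the image of $\sigma B'$ in $\Z^D/B$ has at most two elements. As this group has odd order, $\sigma B'\subset B$. The indices of $B'$ and $B$ are $r_{p'}\prod s_k$ and $r_p\prod s_k$, so $p'=p$ and $\sigma B'=B$. Reducing modulo $s_k$ and modulo $r_p$ gives $\sigma e_k=\pm e_k$ for $k\geq4$, and $\sigma\mu'=\pm\mu$. If $\mu$ is an axis label, we are done.

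Let $\mu=(\varepsilon,2,m)$. Then $h=\sigma$, this matrix is diagonal, and $\mu'=(\varepsilon',2,m)$. The two cosets $\pm\sigma a+w+B$ are distinct, so by \eqref{eq:incl} they are the cosets $\pm\bar a+B$. Hence $2\sigma a\equiv\pm2\bar a\pmod B$. Taking the inner product with $\mu$, we obtain
\[
m+2+\varepsilon'\equiv\pm(m+2-\varepsilon)\pmod{r_p},
\]
and therefore $\varepsilon'=-\varepsilon$.
\end{proof}

\section{Structure of tilings by an irrational polycube}\label{sec:tile}

In this section we construct $P$, and prove Theorem~\ref{thm:high} and Corollary~\ref{cor:aperiodic}. We write $\R^d=\R^2\times\R^D$. The first factor is the \emph{base}, with coordinate vectors $f_1,f_2$, and the second is the \emph{fiber}.

\subsection{The base}
Let $W>LN$ be a large integer and let $S=[-W,W]^2$. Let $\gamma_1,\gamma_2,\gamma_3$ be the half-turns about the midpoints of the top, left and right sides of $S$. They generate the group of maps
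\[
x\mapsto(-1)^{i+j}x+2W(i,j),\qquad i,j\in\Z,
\]
for which $S$ is a fundamental domain. The three centers are also the midpoints of the edges of a triangle $\Delta$. Up to an affine map, this group is therefore the group $\Gamma$ of Section~\ref{sec:plane}, and we identify the two. The triangles $\gamma\Delta$ and $\gamma\gamma_p\Delta$ share an edge of direction $p$.

On the top side of $S$, define the \emph{notch} and the \emph{tab} to be the cells
\[
b_1^-\coloneqq[-1,0]\times[W-1,W],\qquad b_1^+\coloneqq[0,1]\times[W,W+1].
\]
Define $b_2^\pm$ and $b_3^\pm$ on the left and right sides by rotating these cells through quarter-turns about the origin. Then $\gamma_p$ exchanges $b_p^+$ and $b_p^-$. The \emph{core} $C$ is the union of the cells of $S$ other than the three notches.

\subsection{The fibers}
We assign a transversal $A_b$ to each cell $b$ of $C$, in a way that makes the tile connected. Make a list consisting of the members of $\cA$ and, for each of the six sets $A_p^\pm$, a transversal containing it. For each entry $A$ of the list choose a long straight row of cells of $C$, called a \emph{rail}, and set $A_b=A$ on it. The rail for $A_p^\pm$ starts next to $b_p^\pm$ and runs into $S$ perpendicularly to the side, so these six rails form three adjacent pairs. Apart from this, the rails are far from each other, from $\partial S$, and from the central square $S_0=[-L/2,L/2]^2$. Let $C'$ be the set of the remaining cells of $C$. It is connected, and it stays connected when $S_0$ is removed.

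Let $R$ bound the $\ell^1$-norms of all the points of the listed transversals. For each rail and each point $x$ of its transversal, choose a cell $b_x$ of $C'$ next to that rail. If $W$ and the rails are long enough, we can take these cells at $\ell^1$-distance more than $2R+1$ from each other and from $S_0$. Fix a shortest lattice path $x=x^0,x^1,\dots,0$ in $\Z^D$. For a cell $b$ of $C'$ at distance $k\leq\|x\|_1$ from $b_x$, set $A_b=\Sigma+x^k$. On all the other cells of $C'$, set $A_b=\Sigma$. Define
\[
P_0\coloneqq\bigcup_{b\subset C}\bigl(b\times[A_b]\bigr)\ \cup\ \bigcup_{p,\pm}\bigl(b_p^\pm\times[A_p^\pm]\bigr).
\]

This is a polycube. Indeed, the fibers over neighboring cells of $C'$ are translates of the connected set $\Sigma$ by vectors at distance at most $1$, so they intersect. The part of $P_0$ over $C'$ is thus connected. The part over a rail with fiber $[\{x\}]$ is attached to it at $b_x$. The parts over the notches and tabs are attached to their rails.

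\subsection{The keys}
The part of $P_0$ over $S_0$ is the union of the blocks $K_0+Lx$, $x\in\Sigma$, where $K_0=[-L/2,L/2]^d$. We add keys to these blocks, as in \cite{DL1}, but only in the directions of the fiber.

List the vectors $\pm e_1,\dots,\pm e_D$ as $u_1,\dots,u_{2D}$. Let $Z_i$ be the following path of cells. It starts at $10di\,f_1+[0,1]^d$, and takes $i$ steps along $f_1$, one step along $f_2$, and one step along each $e_k$ not parallel to $u_i$. It then runs along $u_i$ up to the last cell of $K_0$. Let $K$ be obtained from $K_0$ by removing each \emph{socket} $Z_i$ and adding each \emph{key} $Z_i-Lu_i$. The translates $K+Lx$, $x\in\Z^D$, tile $S_0\times\R^D$. We define $P$ by replacing each block $K_0+Lx$ of $P_0$ by $K+Lx$.

The projections of the paths $Z_i$ to the base are short paths, far from each other and from $\partial S_0$. So each remaining cell of $K_0$ is joined to the boundary of $S_0$ within its slice parallel to the base. Each key is attached to $K_0$ at its last cell. It follows that $P$ is connected.

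A remaining cell of $K_0$ has at least $d$ neighbors in $K_0$, of which at most two have been removed. A cell of $P$ not over $S_0$ has at least $D$ neighbors in $P$. Hence every tail of $P$ starts at the tip of a key and follows that key. The number of steps before the first turn identifies the index $i$, and the first $i+D+1$ steps span $\R^d$. We conclude that
\begin{equation}\label{eq:rigid}
\parbox{0.82\textwidth}{an isometry that takes a tail of $P$ onto a translate of the path $Z_i$, with the tip going to the first cell, is a translation, and that tail is a key with index $i$.}
\end{equation}
In particular $P$ has no non-trivial symmetry, so a tile $gP$ determines $g$.

\subsection{Layers}

\begin{definition}[Layer]
In a tiling by $P$, the \emph{layer} of a tile $gP$ is the set of all tiles of the form $g(P+Lt)$ with $t\in\Z^D$.
\end{definition}

The layers partition the tiling. If $\nu$ is admissible and has role $\lambda$, then, by the definition of a transversal and by \eqref{eq:ports}, the translates $P+Lt$, $t\in\Lambda_\nu$, tile the set
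\begin{equation}\label{eq:layer}
\cL_\lambda\coloneqq(C\times\R^D)\cup\bigcup_p\bigl(b_p^+\times Y^+_{p,\lambda_p}\bigr)\cup\bigcup_p\bigl(b_p^-\times\overline{\R^D\setminus Y^-_{p,\lambda_p}}\bigr).
\end{equation}

\begin{lemma}[Structure of a layer]\label{lem:layer}
In any tiling by $P$, the layer of a tile $gP$ is $\{g(P+Lt)\colon t\in\Lambda_\nu\}$ for an admissible $\nu$. In particular, its union is $g\cL_\lambda$ for some $\lambda\in J$.
\end{lemma}

\begin{proof}
We may assume that $g$ is the identity. Let $T$ be the set of $t\in\Z^D$ for which $P+Lt$ is a tile. As tiles do not overlap, the sums $\Sigma+T$ and $A+T$, $A\in\cA$, are direct. By Lemma~\ref{lem:force}, it suffices to show that $\Sigma+T$ is closed under adding each $u_i$. After a translation, we need only show that $x+u_i\in\Sigma+T$ when $x\in\Sigma$ and $x+u_i\notin\Sigma$.

In this case the socket $Z_i+Lx$ is not filled by $P$. Its first cell $z_0$ has a neighbor in $P$ in every coordinate direction. By Lemma~\ref{lem:slide}(ii), $z_0$ is one of the unit cubes of the tiling. The tile $g'P$ containing it is therefore a union of cells. By Lemma~\ref{lem:socket}, the socket is a tail of $g'P$. By \eqref{eq:rigid}, $g'$ is the translation taking $Z_i-Lu_i+Lx'$ to $Z_i+Lx$, for some $x'\in\Sigma$. Thus $x+u_i-x'\in T$, as required.
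\end{proof}

\begin{lemma}[Adjacent layers]\label{lem:adjacent}
Suppose that $P$ is a tile and that its layer has role $\lambda$. Then for each $p$ there is a tile $(\gamma_p\times\varphi)P$, where $\varphi$ is an isometry of $\R^D$, whose layer has a role $\lambda'$ with $\varphi(Y^+_{p,\lambda'_p})\subset Y^-_{p,\lambda_p}$.
\end{lemma}

\begin{proof}
We treat $p=1$; the other sides differ only by a quarter-turn of the base. Let $Q$ be a unit cube of the tiling that overlaps the gap $b_1^-\times Y^-_{1,\lambda_1}$. It belongs to a tile $gP$ of another layer, with union $g\cL_{\lambda'}$. The notch has a neighbor in $C$ in both directions of the base. So Lemma~\ref{lem:slide}(ii) gives $Q=b_1^-\times Q'$ for a unit cube $Q'\subset\R^D$. In particular, $\R f_1$ and $\R f_2$ are axes of $gP$.

Suppose that the linear part of $g$ takes some $e_k$ to $\pm f_i$. Since $\cL_{\lambda'}$ is invariant under $LNe_k$, the set $g\cL_{\lambda'}$ contains both cubes $Q\pm LNf_i$. As $W>LN$, one of them lies in $C\times\R^D$, which is already occupied. This is impossible. Hence $g=\gamma\times\varphi$, where $\gamma$ is an isometry of the base. It takes some cell onto $b_1^-$, so it permutes the cells of the base.

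The fiber of $g\cL_{\lambda'}$ over $b_1^-$ lies in $Y^-_{1,\lambda_1}$, so its density is less than $\frac12$. By \eqref{eq:layer}, $\gamma^{-1}b_1^-$ is a tab $b_{p'}^+$, and $\varphi(Y^+_{p',\lambda'_{p'}})\subset Y^-_{1,\lambda_1}$. Lemma~\ref{lem:match} gives $p'=1$.

The cell of $C$ below $b_1^+$ is taken by $\gamma$ to a neighbor of $b_1^-$ outside $C$, that is, to the cell above $b_1^-$. So $\gamma$ is either $\gamma_1$ or the map $(x,y)\mapsto(x-1,2W-y)$. The latter takes the cell $[1,2]\times[W-1,W]$ of $C$ onto $b_1^+$, which would make the two layers overlap. Thus $\gamma=\gamma_1$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
(i) Take a solution for $J$. Let $\lambda(\gamma)$ and $F(\gamma)$ be the role and the ordered frame of the triangle $\gamma\Delta$. For each ordered frame $F$, fix $h_F\in SO(3)$ whose columns span the lines of $F$ in order. Let $\sigma=\operatorname{diag}(1,-1,-1)$. Set $h_\gamma=h_{F(\gamma)}$ if $\gamma$ is a translation, and $h_\gamma=h_{F(\gamma)}\sigma$ if $\gamma$ is a half-turn. Extend these matrices to $\R^D$ by the identity. We claim that the sets
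\[
(\gamma\times h_\gamma)\cL_{\lambda(\gamma)},\qquad\gamma\in\Gamma,
\]
tile $\R^d$. By \eqref{eq:roles} and \eqref{eq:layer}, each of them is tiled by copies of $P$ under orientation-preserving isometries, so the claim gives (i).

The cores $\gamma C$ tile the base, except for the cells $\gamma b_p^+=\gamma\gamma_pb_p^-$. Writing $\mu=\lambda(\gamma)_p$ and $\mu'=\lambda(\gamma\gamma_p)_p$, we must therefore check that
\[
h_\gamma Y^+_{p,\mu}=h_{\gamma\gamma_p}Y^-_{p,\mu'}.
\]
If $\mu$ is a bond, then $h_\gamma=h_{\gamma\gamma_p}\sigma$, and the equality follows from $\sigma\mu=-\mu'$ and $\sigma a=-\bar a$. For an axis label, both $hY^+_{p,e_i}$ and $hY^-_{p,e_i}$ are defined by the condition
\[
x\cdot he_i\in L\bigl(r_p\Z+\{\pm1\}+[-\tfrac12,\tfrac12]\bigr),
\]
together with fixed conditions on $x_4,\dots,x_D$. This set depends only on the line $\R he_i$, so the equality follows from rule (a).

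(ii) Take any tiling by $P$. After an isometry, $P$ itself is a tile. Applying Lemma~\ref{lem:adjacent} repeatedly, we find for every $\gamma\in\Gamma$ a tile of the form $(\gamma\times\varphi_\gamma)P$. Its layer is the unique one that contains $\gamma C\times\R^D$. Hence the role $\lambda(\gamma)$ of this layer and the linear part $h_\gamma$ of $\varphi_\gamma$ depend only on $\gamma$, and $h_{\mathrm{id}}$ is the identity.

By Lemma~\ref{lem:adjacent}, the conclusion of Lemma~\ref{lem:match} holds for
\[
h=h_\gamma^{-1}h_{\gamma\gamma_p},\qquad\mu=\lambda(\gamma)_p,\qquad\mu'=\lambda(\gamma\gamma_p)_p.
\]
In particular, every $h_\gamma$ preserves $\R^3$. Give the triangle $\gamma\Delta$ the role $\lambda(\gamma)$ and the ordered frame $(\R h_\gamma e_1,\R h_\gamma e_2,\R h_\gamma e_3)$. Alternatives (a) and (b) of Lemma~\ref{lem:match} say that this is a solution for $J$. By Proposition~\ref{prop:matching} it is not rational, so some $h_\gamma$ has an irrational entry.
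\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aperiodic}]
Keep the notation of the proof of (ii). The complement of the sets $\gamma C\times\R^D$ contains no ball of radius $2$, so there are no layers other than those found there. Suppose that the tiling has a lattice of periods of rank $d$. A period takes $P$ to a tile, so its base component is a translation in $\Gamma$. The periods with base component zero therefore form a lattice $\Lambda$ of rank $D$ in the fiber. Each of them preserves every layer, so $\Lambda\subset Lh_\gamma\Z^D$ for all $\gamma$. Hence $h_\gamma\Q^D=\Q\Lambda=\Q^D$ for all $\gamma$, contradicting (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Dan} L. Danzer, \emph{A family of 3D-spacefillers not permitting any periodic or quasiperiodic tiling}, Aperiodic '94, World Scientific, 1995, 11--17.

\bibitem{DGGM} J. de Dios Pont, J. Greb\'ik, R. Greenfeld, J. Madrid, \emph{Periodicity and decidability of translational tilings by rational polygonal sets}, arXiv:2408.02151.

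\bibitem{DL1} E. D. Demaine, S. Langerman, \emph{Tiling 3D space by (translates of) a single polycube is undecidable}, arXiv:2610.12392.

\bibitem{DL2} E. D. Demaine, S. Langerman, \emph{Tiling the plane by a single disconnected polyomino is undecidable}, arXiv:2612.35666.

\bibitem{GZ} C. D. Godsil, J. Zaks, \emph{Colouring the sphere}, University of Waterloo research report CORR 88-12, 1988.

\bibitem{Gol} S. W. Golomb, \emph{Tiling with sets of polyominoes}, J. Combin. Theory \textbf{9} (1970), 60--71.

\bibitem{GT} R. Greenfeld, T. Tao, \emph{A counterexample to the periodic tiling conjecture}, Ann. of Math. \textbf{200} (2024), 301--363.

\bibitem{Kel} O.-H. Keller, \emph{\"Uber die l\"uckenlose Erf\"ullung des Raumes mit W\"urfeln}, J. Reine Angew. Math. \textbf{163} (1930), 231--248.

\bibitem{KS} S. Kochen, E. P. Specker, \emph{The problem of hidden variables in quantum mechanics}, J. Math. Mech. \textbf{17} (1967), 59--87.

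\bibitem{MR} L. Man\v{c}inska, D. E. Roberson, \emph{Oddities of quantum colorings}, arXiv:1801.03542.

\bibitem{OAI} OpenAI, \emph{A translational tile with no fully periodic tiling in dimension three}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{Per} O. Perron, \emph{\"Uber l\"uckenlose Ausf\"ullung des $n$-dimensionalen Raumes durch kongruente W\"urfel}, Math. Z. \textbf{46} (1940), 1--26.

\bibitem{SS} S. Szab\'o, A. D. Sands, \emph{Factoring groups into subsets}, CRC Press, 2009.

\bibitem{YO} S. Yu, C. H. Oh, \emph{State-independent proof of Kochen--Specker theorem with 13 rays}, Phys. Rev. Lett. \textbf{108} (2012), 030402.

\bibitem{MO} G. Zaimi, \emph{Does every polycube tiling imply a regular polycube tiling?}, MathOverflow question (author and title cited from memory).

\end{thebibliography}

\end{document}
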